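\documentclass{compositio}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsfonts}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\ddb}{i\partial\bar\partial}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Plectic Hodge structures from split tangent bundles}
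\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every holomorphic splitting of the tangent bundle of a compact K\"ahler manifold induces a canonical plectic Hodge structure on its cohomology, with a hard Lefschetz theorem for each summand. The summands may have any rank, they need not be integrable, and no compatibility with a metric is required.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The cohomology of a product of compact K\"ahler manifolds has one Hodge bidegree for each factor. The same pattern appears on compact quotients of products of upper half-planes (\cite{MS63}), which are products only locally. Nekov\'a\v{r} and Scholl made it the Archimedean part of their plectic conjectures (\cite{NS16}). On the way to his plectic Jacobians, Fornea gave a general condition under which it occurs (\cite{For23}, Theorem A): the manifold should be locally a product of curves, and it should carry a \emph{distinctive} K\"ahler metric, that is, one which is locally a product as well. The Laplacian then preserves the refined types of differential forms. As in Chern's work (\cite{Che57}), this argument applies to summands of any rank, provided they are parallel for some K\"ahler metric.

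\noindent Such a metric need not exist, even on a ruled surface. General splittings of the tangent bundle have mostly been studied in connection with Beauville's conjecture that an integrable splitting comes from a product decomposition of the universal cover (\cite{Bea00}, \cite{Dru00}, \cite{CP02}, \cite{BPT06}, \cite{Hor07}, \cite{Hor08}, \cite{Hor26}). Two recent preprints prove that conjecture for two summands, and prove integrability on rationally connected manifolds (\cite{OAI26a}, \cite{OAI26b}). These results do not provide an invariant product metric, and we do not use them. As far as we know, there is no general construction of plectic Hodge structures beyond the parallel case. In this paper we give one for every splitting.

\subsection{Main results}

Following \cite{NS16} and \cite{For23}, an \emph{$r$-plectic Hodge structure} on a lattice $H$ is a grading of $H\otimes\C$ by subspaces $H^{\alpha,\beta}$, $\alpha,\beta\in\Z^r$, such that conjugation exchanges $H^{\alpha,\beta}$ and $H^{\beta,\alpha}$. We write $|\alpha|=\sum_j\alpha_j$, and $1_j$ for the $j$-th basis vector of $\Z^r$.

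Let $X$ be a connected compact K\"ahler manifold, and let
\[
T_X=T_1\oplus\dots\oplus T_r
\]
be a decomposition into holomorphic subbundles of ranks $n_1,\dots,n_r$. Setting $\Omega^\alpha=\bigotimes_j\wedge^{\alpha_j}T_j^*$, we have $H^{p,q}(X)=\bigoplus_{|\alpha|=p}H^q(X,\Omega^\alpha)$.

\begin{definition}\label{def:main}
For $\alpha,\beta\in\mathbb{N}^r$ we define a subspace of $H^{|\alpha|,|\beta|}(X)$ by
\[
H^{\alpha,\beta}(X):=H^{|\beta|}(X,\Omega^\alpha)\cap\overline{H^{|\alpha|}(X,\Omega^\beta)}.
\]
\end{definition}

\begin{thmx}\label{thmA}
For every holomorphic splitting of the tangent bundle of a compact K\"ahler manifold $X$, and every $k$,
\[
H^k(X,\C)=\bigoplus_{|\alpha|+|\beta|=k}H^{\alpha,\beta}(X).
\]
Hence $H^k(X,\Z)/\mathrm{torsion}$ carries a canonical $r$-plectic Hodge structure refining its Hodge structure. It is compatible with cup products, and with pullback and pushforward along holomorphic maps which respect the splittings.
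\end{thmx}

\begin{remark}
When a distinctive metric exists, this is the structure of \cite[Theorem A]{For23}. In general $H^{\alpha,\beta}(X)$ is not spanned by closed forms of refined type $(\alpha,\beta)$, and the K\"ahler hypothesis cannot be dropped. Examples are given in Section \ref{examples}.
\end{remark}

\subsubsection{Partial Lefschetz operators.}
Each summand satisfies its own hard Lefschetz theorem, as it would on a product.

\begin{thmx}\label{thmB}
Let $\omega$ be any K\"ahler class on $X$, and let $\omega_j$ be its component in $H^{1_j,1_j}(X)$. If $k=n_j-\alpha_j-\beta_j\ge0$, then cup product with $\omega_j^k$ is an isomorphism
\[
H^{\alpha,\beta}(X)\overset{\sim}{\longrightarrow}H^{\alpha+k1_j,\,\beta+k1_j}(X).
\]
Moreover, $\sum_j\omega_j$ satisfies the hard Lefschetz theorem and the Hodge--Riemann relations, and the spaces $H^{\alpha,\beta}(X)$ are pairwise orthogonal for its Hodge inner product.
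\end{thmx}

\subsubsection{Almost orthogonal splittings.}
Theorem \ref{thmA} says that the grading by $\alpha$ commutes with its complex conjugate. We reduce to $r=2$, and bound the commutator by the failure of $T_1$ and $T_2$ to be orthogonal for a K\"ahler metric. The bound does not depend on the K\"ahler class, so the following statement suffices.

\begin{thmx}\label{thmC}
Suppose $r=2$. There are a compact K\"ahler manifold $X'$ with split tangent bundle and a bimeromorphic morphism $X'\to X$ respecting the splittings, such that $X'$ has K\"ahler metrics for which the two summands are uniformly as close to orthogonal as we wish.
\end{thmx}

\noindent Section \ref{sec:nonuni} proves Theorem \ref{thmC} when $X$ is not uniruled, and Section \ref{sec:uni} deduces the general case by induction on the dimension. Section \ref{sec:nonuni} relies on four recent results of K\"ahler birational geometry, which we quote from their arXiv versions and state where they are used. They are due to Ou (\cite{Ou25}), Cao--P\u{a}un (\cite{CP25}), Hacon--Xie (\cite{HX26}) and Fujino (\cite{Fuj26}).

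\section{Split K\"ahler manifolds}

Until Section \ref{sec:final} there are two summands, and $n=n_1+n_2=\dim X$.

\begin{definition}
A \emph{split manifold} is a connected compact K\"ahler manifold $X$ with a holomorphic decomposition $T_X=T_1\oplus T_2$, where a summand may be zero. A \emph{morphism} of split manifolds is a holomorphic map whose differential sends $T_j$ into $T_j$ for $j=1,2$. A bimeromorphic morphism is called a \emph{split modification}.
\end{definition}

\begin{definition}
The \emph{defect} of a K\"ahler metric on a split manifold is the supremum of $|\langle v_1,v_2\rangle|$ over all points $x$ and all $v_j\in T_{j,x}$ of norm at most $1$. The manifold is \emph{almost orthogonal} if it has K\"ahler metrics of arbitrarily small defect.
\end{definition}

\begin{lemma}\label{adiabatic}
Let $f\colon X\to Y$ be a morphism of split manifolds such that $df$ is injective on $T_2$ at every point. If $Y$ is almost orthogonal, so is $X$.
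\end{lemma}
\begin{proof}
Let $\omega_Y$ have defect $\delta$, let $\omega_X$ be any K\"ahler form, and put $\omega_\varepsilon=f^*\omega_Y+\varepsilon\omega_X$. For $v_j\in T_j$ we have $\sqrt{\varepsilon}\,|v_1|_X\le|v_1|_\varepsilon$ and $|v_2|_X\le C|v_2|_\varepsilon$, with $C$ independent of $\varepsilon$. So the defect of $\omega_\varepsilon$ is at most $\delta+C\sqrt{\varepsilon}$.
\end{proof}

\subsubsection{Examples.}\label{examples}
Let $\Gamma\subset\mathrm{PSL}_2(\R)$ be a torsion-free cocompact lattice, acting diagonally on the product of $\PP^1$ and the upper half-plane. The quotient $X$ is a ruled surface, and it is rigidified in the sense of \cite{For23}. Let $T_1$ be tangent to the ruling. The class $c_1(T_1)$ is a non-zero element of $H^{1_1,1_1}(X)$. A smooth closed form of refined type $(1_1,1_1)$ comes from a smooth $\Gamma$-invariant $2$-form on $\PP^1$, so it vanishes, because $\Gamma$ contains hyperbolic elements. Hence $X$ has no distinctive metric. It is nevertheless almost orthogonal, by Lemma \ref{adiabatic}.

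Non-integrable splittings exist on the product of $\PP^1$ with an abelian surface (\cite{Bea00}). Finally, the Hopf surface $(\C^2\setminus\{0\})/2^{\Z}$ is rigidified and has $b_1=1$, so Theorem \ref{thmA} fails for compact complex manifolds in general.

\subsection{Partial degrees}

Let $D$ be the operator on differential forms which is multiplication by $\alpha_1$ on $(0,q)$-forms with values in $\Omega^\alpha$. It is a derivation which commutes with $\bar\partial$. Through the Dolbeault isomorphism it induces a derivation of the ring $H^*(X,\C)$, again denoted by $D$, which preserves each $H^{p,q}$ and equals $n_1$ on $H^{2n}$. We set
\[
\bar Du=\overline{D\bar u},\qquad E=D+\bar D,\qquad J=i(D-\bar D).
\]
The derivations $E$ and $J$ are real. All four operators commute with pullback by morphisms. Our aim is the identity $[D,\bar D]=0$, or equivalently $[J,E]=0$. It is trivial on forms, but $D$ does not preserve closed forms.

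\subsection{Resolutions}

We use the functorial resolution of reduced complex spaces (\cite{Wlo09}). Over a relatively compact open set it is a finite sequence of blow-ups. It is an isomorphism over the smooth locus, and it commutes with local isomorphisms. Therefore automorphisms lift to it, and so do holomorphic vector fields, through their flows. The resolution of a compact K\"ahler space is K\"ahler.

\section{Lefschetz operators}

\subsection{Hodge inner products}

Let $\cP$ be the connected component, containing the K\"ahler cone, of the set of classes in $H^{1,1}(X,\R)$ which satisfy the hard Lefschetz theorem. By continuity, its elements satisfy the Hodge--Riemann relations. Write $L_x$ for cup product with $x$, and let $h$ act as $k-n$ on $H^k$. A class $a\in\cP$ determines an $\mathfrak{sl}_2$-triple $(L,h,\Lambda)$ with $L=L_a$, and the element $w=e^Le^{-\Lambda}e^L$. Its Hodge inner product makes the spaces $H^{p,q}$ orthogonal, and is given by
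\begin{equation}\label{inner}
\langle u,v\rangle=i^{p-q}(-1)^{(p+q)(p+q-1)/2}\int_Xu\cdot w\bar v\qquad\forall\ u,v\in H^{p,q}.
\end{equation}
When $a$ is the class of a K\"ahler form, this is the $L^2$ product of harmonic representatives. A star denotes the adjoint for \eqref{inner}. For $x\in H^{1,1}(X,\R)$ we put $h_x=[L_x,\Lambda]$.

The next two lemmas are not new: compare \cite{LL97} for the first, and \cite[Proposition 3.11]{LZ26} for the convexity in the second. We include the short proofs.

\begin{lemma}\label{adjoints}
We have $[h_x,L]=2L_x$ and $[h_x,\Lambda]=-2L_x^*$. If $B$ is a real derivation of $H^*(X,\C)$ which preserves each $H^{p,q}$ and acts as the scalar $c$ on $H^{2n}$, then
\[
B+B^*=c+h_{Ba}\qquad\text{and}\qquad[B,\Lambda]=-L_{Ba}^*.
\]
\end{lemma}
\begin{proof}
The operator $L_x$ has weight $2$ and commutes with $L$. So there is a map of $\mathfrak{sl}_2$-modules from the adjoint representation to $\mathrm{End}\,H^*(X,\C)$ sending $L$ to $L_x$. This gives
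\[
[h_x,L]=2L_x,\qquad w^{-1}h_xw=-h_x,\qquad w^{-1}L_xw=\tfrac12[h_x,\Lambda].
\]
From \eqref{inner} we read off $L_x^*=-w^{-1}L_xw$ and $B^*=c-w^{-1}Bw$. Since $[B,L]=L_{Ba}$, the operator $B-\frac12h_{Ba}$ commutes with $L$ and $h$, hence with $\Lambda$ and $w$. All the claims follow.
\end{proof}

\begin{lemma}\label{convex}
The cone $\cP$ is convex. If $a,b\in\overline{\cP}$ and $\int a^n=\int b^n$, then $\int ba^{n-1}\ge\int a^n$.
\end{lemma}
\begin{proof}
Fix bases, and set $\phi(a)=\sum_{k\ge1}k\log|\det(L_a^k\colon H^{n-k}\to H^{n+k})|$. Moving $a$ in the direction $x$ changes $L$ to first order by $\frac12[h_x,L]$, and therefore changes $\Lambda$ by $\frac12[h_x,\Lambda]=-L_x^*$. Thus
\[
\partial_x\phi=\tfrac12\tr(hh_x)=\tr(L_x\Lambda),\qquad\partial_x^2\phi=-\tr(L_xL_x^*)\le0.
\]
On a segment contained in $\cP$, the function $\phi$ is therefore bounded below by its minimum at the endpoints. Since $\phi$ tends to $-\infty$ at each boundary point of $\cP$, the set of pairs joined by a segment in $\cP$ is closed in $\cP\times\cP$. It is also open and non-empty, so $\cP$ is convex.

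By the Hodge--Riemann relations on $H^{1,1}$, the homogeneous function $(\int a^n)^{1/n}$ is concave on $\cP$. This gives $\int ba^{n-1}\ge(\int b^n)^{1/n}(\int a^n)^{1-1/n}$ on $\cP$, hence on its closure.
\end{proof}

\subsection{Split classes}

Set $V_j=H^1(X,T_j^*)\cap H^{1,1}(X,\R)$. We call the elements of $V_1\oplus V_2$ \emph{split classes}. On $H^{1,1}$ the operators $D$ and $\bar D$ are idempotent, so $S:=E-1$ satisfies
\begin{equation}\label{SJ}
SJ=-JS,\qquad J^2=S^2-1\qquad\text{on }H^{1,1}(X,\R).
\end{equation}

\begin{lemma}\label{splitpart}
There is a decomposition $H^{1,1}(X,\R)=V_1\oplus V_2\oplus V_0$, in which $V_1\oplus V_2$ is the kernel and $V_0$ is the image of $J$. The operator $S$ is semisimple on $H^{1,1}(X,\R)$. If $a\mapsto a^0$ denotes the projection onto $V_1\oplus V_2$, then $a^0\in\cP$ for all $a\in\cP$, and
\begin{equation}\label{sign}
\int_X(a-a^0)\,a^{n-1}\le0\qquad\forall\ a\in\overline{\cP}.
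\end{equation}
\end{lemma}
\begin{proof}
Let $\mathfrak{a}$ be the Lie algebra of endomorphisms $B$ of $H^{1,1}(X,\R)$ such that $\int Bx\cdot x^{n-1}=0$ for all $x$. If $B\in\mathfrak{a}$ and $B^2=0$, then $B=0$. This is clear for $n=1$. For $n\ge2$, differentiating in the direction $Bx$ gives $\int(Bx)^2x^{n-2}=0$, so $Bx=0$ for every K\"ahler class $x$ by the Hodge index theorem.

The algebra $\mathfrak{a}$ contains $J$, and it contains $S$ up to a scalar. As $[S,S^kJ]=2S^{k+1}J$, it contains $q(S)J$ for every real polynomial $q$.

Decompose $H^{1,1}(X,\R)=V_+\oplus V_-\oplus V_0$ according to the sign of the real part of the eigenvalues of $S$. By \eqref{SJ}, $J$ maps $V_\pm$ to $V_\mp$ and preserves $V_0$. The projectors $\pi_\pm$ onto $V_\pm$ are real polynomials in $S$, and $(\pi_\pm J)^2=0$. Hence $J=0$ on $V_\pm$, and there $S=\pm1$ by \eqref{SJ}. This means that $V_+=V_1$ and $V_-=V_2$.

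On $V_0$ the eigenvalues of $J^2$ are real and at most $-1$, so $J$ is invertible there. The nilpotent part $N$ of $S$ vanishes on $V_\pm$ and anticommutes with $J$. If $N\neq0$ and $N^k$ is its last non-zero power, then $N^kJ$ is a non-zero element of $\mathfrak{a}$ of square zero, which is impossible. So $S$ is semisimple, and $J$ is semisimple with imaginary eigenvalues.

It follows that the closure of $\{e^{\theta J}\}_{\theta\in\R}$ in $\mathrm{GL}(H^{1,1}(X,\R))$ is a compact group, and that $a^0$ is the average of the orbit of $a$. The $e^{\theta J}$ come from ring automorphisms which fix $H^{2n}$. So this compact group preserves $\int a^n$ and the cone $\overline{\cP}$, hence also its interior $\cP$. The remaining claims follow from Lemma \ref{convex} by averaging.
\end{proof}

\begin{proposition}\label{sl2}
Let $a=a_1+a_2\in\cP$ with $a_j\in V_j$, and put $L_j=L_{a_j}$ and $h_1=h_{a_1}$. For the Hodge inner product of $a$, the triple $(L_1,h_1,L_1^*)$ is an $\mathfrak{sl}_2$-triple, and $E$ is a normal operator with $E+E^*=2(n_1+h_1)$.
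\end{proposition}
\begin{proof}
We have $[E,L_1]=2L_1$, $[E,L_2]=0$ and $\Lambda=L_1^*+L_2^*$. Lemma \ref{adjoints} gives the formula for $E+E^*$, and $[E,\Lambda]=-2L_1^*$. Put
\[
M=[L_1,L_2^*]=h_1-[L_1,L_1^*],\qquad Q=[h_1,L_2]=\tfrac12[E^*,L_2].
\]
Then $[E,h_1]=2M$. Since $[L_1,L_2]=0$, the Jacobi identity gives
\[
\tfrac12[E,Q]=[M,L_2]=Q-[L_1,[L_1^*,L_2]].
\]
For the inner product $(A,B)=\tr(AB^*)$ we have $(L_2,Q)=\frac12([E,L_2],L_2)=0$. Therefore
\[
\|Q\|^2=\tfrac12(L_2,[E,Q])=-\|[L_1^*,L_2]\|^2=-\|M\|^2,
\]
and $Q=M=0$. Thus $E$ commutes with $h_1$, hence with $E^*$. Moreover $[L_1,L_1^*]=h_1$, and $[h_1,L_1]=[h_1,L]=2L_1$.
\end{proof}

\subsection{Metrics of small defect}

\begin{proposition}\label{commute}
If $X$ is almost orthogonal, then $[D,\bar D]=0$ on $H^*(X,\C)$.
\end{proposition}
\begin{proof}
Let $\omega$ be a K\"ahler form of defect $\delta\le\frac12$, with class $a$. We use the operator norm of its Hodge inner product. All implied constants depend only on $n$.

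On forms we have the pointwise bounds $D=O(1)$, $D-D^*=O(\delta)$ and $D\omega-\bar D\omega=O(\delta)$. The operator $D$ on cohomology is obtained by applying the pointwise operator to a harmonic form and projecting orthogonally onto harmonic forms. In the same way $L_{Da}$ is obtained from the wedge product with the $\bar\partial$-closed form $D\omega$. The conjugate statements hold too. Hence, on cohomology,
\[
E,\,J,\,L,\,\Lambda=O(1),\qquad E-E^*=O(\delta),\qquad L_{Ja}=O(\delta).
\]
By \eqref{SJ} we have $JEa=(2-E)Ja$. With Lemma \ref{adjoints} this gives
\[
[J,L_{Ea}]=2L_{Ja}-[E,L_{Ja}]=O(\delta),\qquad[J,\Lambda]=-L_{Ja}^*=O(\delta).
\]
Now $L_{Ea}=[E,L]=O(1)$, and $2E=2n_1+[L_{Ea},\Lambda]+O(\delta)$ by Lemma \ref{adjoints}. So $C:=[J,E]=O(\delta)$. The spectrum of $C$ does not depend on $\omega$, hence $C$ is nilpotent.

On $H^{1,1}(X,\R)$ we have $C=2JS$ and $C^2=-4J^2S^2$. On $V_0$ the operator $J^2$ is invertible and commutes with the semisimple operator $S$, so $S=0$ there. Thus $C$ vanishes on $H^{1,1}$. It is a real derivation which vanishes on $H^{2n}$, so $C+C^*=0$ by Lemma \ref{adjoints}. A nilpotent skew-adjoint operator is zero.
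\end{proof}

\section{Non-uniruled manifolds}\label{sec:nonuni}

In this section $X$ is a split manifold which is not uniruled, with $n_1,n_2>0$. We write $K=c_1(K_X)$.

\subsection{Invariant volume forms}

The canonical bundle of a non-uniruled compact K\"ahler manifold is pseudoeffective (\cite{Ou25}, Theorem 1.1). So is the determinant of every torsion-free quotient of its cotangent bundle (\cite{CP25}, Theorem 1.4). Thus $\det T_j^*$ has a singular metric with local plurisubharmonic weights $\psi_j$.

As in \cite{Hor07}, we apply Demailly's theorem (\cite{Dem02}) to the twisted $n_j$-form $\theta_j$ given by the inclusion $\det T_j^*\subset\Omega^{n_j}_X$. It says that the kernel of $\theta_j$ is integrable, and its proof (loc.\ cit., Section 2) shows that $\partial\theta_j=-\partial\psi_j\wedge\theta_j$ almost everywhere. So the splitting comes from local product coordinates $(z_1,z_2)\in\C^{n_1}\times\C^{n_2}$. In the coordinate frame $dz_j$ of $\det T_j^*$, the weight $\psi_j$ depends only on $z_j$. Hence
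\[
\mu_j=e^{\psi_j}\,i^{n_j^2}\,dz_j\wedge d\bar z_j
\]
is a global closed positive form with bounded coefficients.

If the transition functions $g$ of a line bundle depend only on $z_j$, then the cocycle $d\log g$ shows that its Chern class lies in $V_j$. In particular $K$ is a split class.

\begin{proposition}\label{CY}
If $X$ has a split K\"ahler class, then $X$ is almost orthogonal.
\end{proposition}
\begin{proof}
Let $\omega$ be a K\"ahler form whose class $a=a_1+a_2$ is split.

\emph{Step 1: the classes of the $\mu_j$.} The class $[\mu_1]$ is real and $D[\mu_1]=n_1[\mu_1]$, so it is an eigenvector of $E$ with eigenvalue $2n_1$. By Proposition \ref{sl2} it has $h_1$-weight $n_1$, and so it lies in the image of $L_1^{n_1}$. For degree reasons it is a multiple of $a_1^{n_1}$. The same holds for $\mu_2$. Since $a_j^{n_j+1}=0$, we have
\[
v:=\int_X\frac{a^n}{n!}=\int_X\frac{a_1^{n_1}a_2^{n_2}}{n_1!\,n_2!},
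\]
and pairing with powers of $a$ shows that both multiples are positive. We rescale so that $[\mu_j]=a_j^{n_j}/n_j!$. Then $\mu=\mu_1\wedge\mu_2$ has mass $v$, and $\mu=e^\psi\omega^n/n!$ with $\psi$ quasi-plurisubharmonic.

\emph{Step 2: a degenerate orthogonal metric.} Choose smooth functions $\psi^{(k)}$ decreasing to $\psi$ with $\ddb\psi^{(k)}\ge-C\omega$ (\cite{Dem92}). By \cite{Yau78} there are K\"ahler forms $\eta_k=\omega+\ddb\phi_k$ with
\[
\eta_k^n=c_ke^{\psi^{(k)}}\omega^n,\qquad\sup\phi_k=0,
\]
and $c_k\to1$. Yau's uniform and Laplacian estimates need only an upper bound for the logarithm of the density and a lower bound for its Laplacian (see also \cite{Pau08}). Therefore $|\phi_k|\le C$ and $\eta_k\le C\omega$. The equation then gives $\eta_k\ge C^{-1}e^\psi\omega$.

Write $(1,1)$-forms as Hermitian block matrices with respect to $T_1\oplus T_2$, and define $g_k$ by
\[
\det\eta_k=g_k\det(\eta_k)_{11}\det(\eta_k)_{22}.
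\]
We have $0<g_k\le1-\delta_k^2$, where $\delta_k$ is the pointwise defect of $\eta_k$. By Step 1, the measures
\[
\nu_1=\frac{\eta_k^{n_1}}{n_1!}\wedge\mu_2\qquad\text{and}\qquad\nu_2=\mu_1\wedge\frac{\eta_k^{n_2}}{n_2!}
\]
both have mass $v$. Their densities satisfy $\nu_1\nu_2=g_k^{-1}\mu\cdot\eta_k^n/n!\ge c_kg_k^{-1}\mu^2$. The Cauchy--Schwarz inequality gives
\[
\int_Xg_k^{-1/2}\mu\le c_k^{-1/2}\,v=c_k^{-1/2}\int_X\mu.
\]
So $\delta_k\to0$ in measure, and the bounded sequence $(\eta_k)_{12}$ tends to $0$ in $L^1$. Along a subsequence, $\eta_k$ converges weak-$*$ in $L^\infty$ to a form $\eta$ which has $\eta_{12}=0$ and is positive definite almost everywhere.

\emph{Step 3: removing the degeneracy.} We take one step of the Ricci iteration (\cite{Rub08}). Fix $\varepsilon>0$ such that $\omega'=\omega-\varepsilon\Ric(\omega)$ is positive. By the theorem of Aubin and Yau there are K\"ahler forms $\omega_k=\omega'+\ddb u_k$ with
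\[
\omega_k^n=e^{(u_k-\phi_k)/\varepsilon}\omega^n,\qquad\text{so that}\qquad\varepsilon\Ric(\omega_k)=\eta_k-\omega_k.
\]
The maximum principle bounds $u_k$. As $\ddb(u_k-\phi_k)\ge-C\omega$, the Laplacian estimate gives $C^{-1}\omega\le\omega_k\le C\omega$. So $u_k-\phi_k$ has bounded Laplacian, and is bounded in $C^1$. The Evans--Krylov estimate (\cite{Wan12}) now bounds $\omega_k$ in a H\"older norm. Along a subsequence, $\omega_k$ converges uniformly to a continuous positive definite form $\omega_\infty$.

The Chern--Weil formula for subbundles gives
\[
2\pi n\int_Xc_1(T_j)\,\omega_k^{n-1}\le\int_X\tr\big(\Ric(\omega_k)|_{T_j}\big)\,\omega_k^n,
\]
where traces are taken with respect to $\omega_k$. Adding these inequalities for $j=1,2$ and substituting for the Ricci form, we find
\[
\int_X\Big(\tr\eta_k-\tr(\eta_k|_{T_1})-\tr(\eta_k|_{T_2})\Big)\,\omega_k^n\le0.
\]
Let $G$ be the matrix of $\omega_\infty$. In the limit, the inequality reads
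\[
\sum_{j=1}^2\int_X\tr\Big(\big((G^{-1})_{jj}-(G_{jj})^{-1}\big)\eta_{jj}\Big)\,\omega_\infty^n\le0.
\]
By the Schur complement formula, $(G^{-1})_{jj}\ge(G_{jj})^{-1}$, with equality only where $G_{12}=0$. As $\eta_{jj}>0$ almost everywhere, $G_{12}=0$. By uniform convergence, the defect of $\omega_k$ tends to $0$.
\end{proof}

\subsection{Local products}

To find a split K\"ahler class we follow the splitting through the minimal model program. A related strategy is used for Fano varieties in \cite{Hor26}.

\begin{definition}
A \emph{local product} is an irreducible normal compact K\"ahler space $Z$ with a splitting of the tangent bundle of its smooth locus, such that every point has a neighbourhood of the form $U_1\times U_2$ inducing the splitting. An irreducible curve in $Z$ is a \emph{$1$-curve} if the second coordinate is locally constant on it, and a \emph{$2$-curve} if the first one is.
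\end{definition}

A bimeromorphic morphism of local products which generically respects the splittings is locally of the form $f_1\times f_2$. So are the transition maps between charts.

\begin{lemma}\label{resolve}
Every local product $Z$ has a projective resolution $W\to Z$ by a split manifold, compatible with the splittings. Two local products related by a bimeromorphic map respecting the splittings are dominated by a common split manifold. The exceptional prime divisors of these morphisms have split classes.
\end{lemma}
\begin{proof}
Take a finite atlas of relatively compact charts. Apply the functorial resolution to the disjoint union of the first factors, and then to that of the second factors. The transition maps match the centres, so we obtain a finite sequence of blow-ups of $Z$ ending with a smooth local product.

For the second claim, it suffices to show that the normalized graph of $Z\dashrightarrow Z'$ is a local product. Let $\Gamma$ be an irreducible component of the graph in a product chart of $Z\times Z'$. Near a general point it is a product. So $(x,x')\mapsto(x_1,x'_2)$ sends an open subset of $\Gamma\times\Gamma$, and hence all of it, into $\Gamma$. Thus $\Gamma$ is a product, and so is its normalization.

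Finally, the exceptional locus of $f_1\times f_2$ is the union of the preimages of those of $f_1$ and $f_2$. Hence each exceptional prime divisor has local equations depending only on $z_j$, for a fixed $j$, and its class lies in $V_j$.
\end{proof}

We now state what we need from the K\"ahler minimal model program. Let $b$ be a big class on $X$. By \cite{Dem92}, the pullback of $b$ to a suitable modification is the sum of a nef class and an effective $\R$-divisor. So for $t\gg0$ the big class $K+b/t$ is the log canonical class of a generalized klt pair with big boundary. By \cite[Theorem 1.5 and Corollary 1.8]{HX26}, the program with scaling for this pair is a finite sequence of divisorial contractions and flips
\begin{equation}\label{mmp}
X=X_0\dashrightarrow X_1\dashrightarrow\cdots\dashrightarrow X_m
\end{equation}
of compact K\"ahler spaces, ending with a log terminal model. Thus, on a common resolution $\pi\colon W\to X$, $q\colon W\to X_m$, the class $\pi^*(K+b/t)$ is the sum of the pullback of a nef and big class on $X_m$ and of an effective $q$-exceptional $\R$-divisor.

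Each step comes from a projective bimeromorphic contraction $f\colon Z\to Z'$ of K\"ahler spaces. The curves contracted by $f$ are proportional as linear forms on $H^{1,1}_{\mathrm{BC}}(Z)$. If $f$ is small, its flip is $\mathrm{Proj}\bigoplus_{k\ge0}f_*\cL^{-k}$, with $\cL$ an $f$-ample line bundle. Both $Z$ and $Z'$ underlie generalized klt pairs, so they locally carry klt boundaries (\cite{DHY23}, Section 2). In particular their singularities are rational, and $R^1f_*\cO_Z=0$. Moreover, the fibres of a projective bimeromorphic morphism from a normal space onto a klt space are simply connected (\cite{Tak03}) and rationally chain connected (\cite{Fuj26}, Corollary 1.2).

\begin{lemma}\label{steps}
Every space in \eqref{mmp} is a local product, for the splitting induced by that of $X$.
\end{lemma}
\begin{proof}
Let $f\colon Z\to Z'$ be one of the contractions, with $Z$ a local product.

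\emph{Step 1: $f$ does not contract both a $1$-curve and a $2$-curve.} Let $\rho\colon W\to Z$ be as in Lemma \ref{resolve}, and let $\gamma$ be the pullback of a K\"ahler form on $Z$. The degree of $E[\gamma]$ on a curve $C\subset W$ is $2\operatorname{Re}\int_CD\gamma$. On a tangent vector $v=v_1+v_2$ we have $D\gamma(v,\bar v)=\gamma(v_1,\bar v)$. So this degree is zero if $\rho(C)$ is a point or a $2$-curve, and it equals $2\int_C\gamma>0$ if $\rho(C)$ is a $1$-curve.

As $Z$ has rational singularities, a class which vanishes on all $\rho$-contracted curves comes from $H^{1,1}_{\mathrm{BC}}(Z)$ (\cite{HP16}, Lemma 3.3). So some class on $Z$ is positive on $1$-curves and zero on $2$-curves, and these cannot be proportional.

\emph{Step 2: the fibres lie in leaves.} Let $F$ be a fibre, and let $c\colon\PP^1\to F$ be non-constant. The local formula
\[
\Phi(s,t)=(c_1(s),c_2(t))
\]
defines a holomorphic map to $Z$ on a small connected neighbourhood of the diagonal of $\PP^1\times\PP^1$. We may assume that $f\circ\Phi$ takes values in a Stein open set. The graphs of M\"obius maps close to the identity are compact, meet the diagonal, and fill an open set. Hence $f\circ\Phi$ is constant, and $\Phi$ takes values in the projective set $F$.

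The complement of the diagonal is a Stein surface. By the Hartogs theorem for meromorphic functions, $\Phi$ extends to a rational map $\PP^1\times\PP^1\dashrightarrow F$. If the image of $c$ were neither a $1$-curve nor a $2$-curve, the two rulings would give a $1$-curve and a $2$-curve in $F$, against Step 1.

Using Step 1 again, we may assume that all rational curves in $F$ are $1$-curves. By chain connectedness, $F$ then lies in one leaf of the first foliation. A leaf meets a chart in countably many slices $U_1\times\{x_2\}$, so the second coordinate is locally constant on $F$.

\emph{Step 3: the contraction and the flip.} Since $F$ is simply connected, the germ of a second projection continues to a map $p_2\colon U\to U_2$ on a neighbourhood $U$ of $F$, with $p_2(F)=\{0\}$. Put $M=p_2^{-1}(0)$. The local retractions $(x_1,x_2)\mapsto(x_1,0)$ agree near $F$, and give a map $p_1$ to $M$. After shrinking, $(p_1,p_2)$ identifies $U$ with $M\times U_2$.

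Shrink further so that $f(U)$ lies in a Stein open set and $f|_M$ is proper over a neighbourhood of $f(F)$. Let $f_1\colon M\to U_1'$ be the Stein factorization of $f|_M$. Then $f$ is constant on the fibres of $f_1\times\mathrm{id}$. The induced map $U_1'\times U_2\to Z'$ is generically injective, and its fibre over $f(F)$ is a point. By normality it is a local isomorphism at that point. So $Z'$ is a local product.

The bundles $\cL$ and $p_1^*(\cL|_M)$ have the same Chern class on $F$. They are isomorphic near $F$, because $R^1f_*\cO_Z=0$. So the algebra $\bigoplus_kf_*\cL^{-k}$ is locally pulled back from $U_1'$, and the flip is a local product too.
\end{proof}

\subsection{Existence of split K\"ahler classes}

Lemmas \ref{resolve} and \ref{steps} give the following decomposition. For every big class $b$ and every $t\gg0$, there is a split modification $\pi\colon W\to X$ such that
\begin{equation}\label{zariski}
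\pi^*(b+tK)=P+N,\qquad\int_WNP^{n-1}=0,
\end{equation}
where $P$ is nef and big, and $N$ is a split class represented by an effective $\R$-divisor. The integral vanishes because $P$ comes from $X_m$ and $N$ is exceptional over $X_m$.

\begin{proposition}\label{splitclass}
Some split modification of $X$ has a split K\"ahler class.
\end{proposition}
\begin{proof}
Let $a$ be a K\"ahler class, and write $a=a^0+x$ with $x\in V_0$. Consider the set
\[
I=\{s\in[0,1]\ \mid\ a^0+sx+tK\text{ is big for some }t\ge0\},
\]
which contains $1$. We first show that $0\in I$. Fix $c>0$ such that $\frac1{2n}a-c'x$ is K\"ahler for all $c'\in[0,c]$.

Let $s\in I$ be positive. For $t\gg0$, write $\pi^*(a^0+sx+tK)=P+N$ as in \eqref{zariski}. Since $\pi^*$ commutes with $J$, we have $P-P^0=s\pi^*x$. Hence $\int\pi^*x\cdot P^{n-1}\le0$ by \eqref{sign}. As $K$ is pseudoeffective,
\[
\int_W\pi^*a\cdot P^{n-1}\le\int_W\pi^*(a+tK)\,P^{n-1}=\int_W\big(P+N+(1-s)\pi^*x\big)P^{n-1}\le\int_WP^n.
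\]
By \cite{Pop16}, a difference $P-P'$ of nef classes is big whenever $\int P^n>n\int P'P^{n-1}$. So $P-\frac1{2n}\pi^*a$ is big, and so is $a^0+sx+tK-\frac1{2n}a$. Therefore $I$ contains $[s-c,s]\cap[0,1]$. Since $c$ does not depend on $s$, we conclude that $0\in I$.

Thus for small $\varepsilon>0$ and large $t$ we can write $\pi^*(a^0+tK-\varepsilon a)=P+N$ as in \eqref{zariski}. Take a K\"ahler class $\kappa$ on $W$, and write $\kappa=\pi^*y+N'$, where $N'$ is a real combination of $\pi$-exceptional divisors. Then
\[
\pi^*(a^0+tK)-N+\varepsilon'N'=P+\pi^*(\varepsilon a-\varepsilon'y)+\varepsilon'\kappa.
\]
The left side is split. The right side is K\"ahler for small $\varepsilon'>0$.
\end{proof}

\noindent A modification of $X$ is again non-uniruled. So Propositions \ref{splitclass} and \ref{CY} prove Theorem \ref{thmC} for $X$.

\section{Uniruled manifolds}\label{sec:uni}

In this section $X$ is a uniruled split manifold with $n_1,n_2>0$. We prove the following reduction step.

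\begin{proposition}\label{reduction}
Up to exchanging $T_1$ and $T_2$, there are a split modification $X'\to X$ and a surjective morphism of split manifolds $f'\colon X'\to Y'$ with connected fibres, such that $\dim Y'<n$ and $df'$ maps $T_2$ isomorphically onto $f'^*T_2$.
\end{proposition}

\noindent The main difficulty is to make the base smooth while keeping its splitting holomorphic. We use the partial connection
\[
\nabla_\xi s=\pr_2[\xi,s],\qquad\xi\in T_1,\ s\in T_2,
\]
which is defined whether or not the summands are integrable.

\subsection{A rationally connected fibration}

The splitting of $T_F$ in the next proof is an observation of H\"oring (\cite{Hor08}, \cite{Hor26}). For the use of rational curves in this setting, see also \cite{CP02}.

\begin{lemma}\label{fibration}
Up to exchanging the summands, there is an almost holomorphic fibration of $X$ whose general fibre is rationally connected, of positive dimension, and tangent to $T_1$.
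\end{lemma}
\begin{proof}
The general fibre of the rational quotient of $X$ is projective and rationally connected, with trivial normal bundle (\cite{Cam04}). By \cite[IV.2.9]{Kol96} it contains a rational curve $c\colon\PP^1\to X$ with
\[
c^*T_X\cong\cO(2)\oplus\cO(1)^{\oplus k}\oplus\cO^{\oplus n-k-1}.
\]
For $c$ and its small deformations, $\mathrm{Hom}(T_{\PP^1},c^*T_X)$ is the line spanned by $dc$. So $dc$ is an eigenvector of $\pr_1$, and all these curves are tangent to the same summand, say $T_1$.

Together with their limits they form a compact covering family of connected cycles, whose components are rational curves tangent to $T_1$. Consider Campana's quotient by this family (\cite{Cam04}, Theorem 1.1). It is an almost holomorphic fibration, and any two points of a very general fibre $F$ are joined in $F$ by a chain of members of the family. Hence $F$ is projective and rationally connected.

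The normal bundle of $F$ is trivial and $H^0(F,\Omega^1_F)=0$. So $\pr_1$ and $\pr_2$ preserve $T_F$, which splits as $T_1^F\oplus T_2^F$. The partial connection of this splitting shows that $T_2^F$ has degree zero on curves tangent to $T_1^F$. The components of the cycles contained in $F$ span $N_1(F)$ (\cite{Kol96}, IV.3.13.3), so $c_1(T_2^F)$ is numerically trivial. But a non-zero summand of $T_F$ is ample on a very free curve. Therefore $T_2^F=0$.
\end{proof}

Let $Y$ be the normalization of the closure $\bar Y$ of the set of general fibres in the cycle space of $X$. It is a compact K\"ahler space (\cite{Var89}). Let $\Gamma$ be the normalized graph of $X\dashrightarrow\bar Y$, with its projections
\[
e\colon\Gamma\to X,\qquad q\colon\Gamma\to Y.
\]
All fibres of $q$ have the same dimension $d>0$. Over a smooth Zariski open set $Y^\circ\subset Y$, the fibration is a proper submersion $f\colon X^\circ\to Y^\circ$, with $X^\circ$ Zariski open in $X$.

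On $X^\circ$ we have $f^*T_{Y^\circ}=T_1/T_{X^\circ/Y^\circ}\oplus T_2$. The projectors are constant on the fibres of $f$, so this splitting descends to $Y^\circ$. Denote the second summand by $\cV\subset T_{Y^\circ}$, so that $f^*\cV\cong T_2$. A vector $v\in\cV_y$ is thus a section of $T_2$ over the fibre $F_y$. Fix a Hermitian metric on $X$, and put $\|v\|=\max_{F_y}|v|$.

\begin{lemma}\label{harnack}
There is a constant $C$ such that $\|v\|\le C\min_{F_y}|v|$ for all $y\in Y^\circ$ and all $v\in\cV_y$.
\end{lemma}
\begin{proof}
The partial connection lifts $T_1$ to a holomorphic distribution $\mathcal{H}$ on the total space of $T_2$. Since $T_2|_{F_y}$ is trivial and $F_y$ has no holomorphic $1$-forms, every $v\in\cV_y$ is parallel. So its graph is tangent to $\mathcal{H}$.

Suppose that $\|v_k\|=1$ and $\min|v_k|\to0$. The graphs of the $v_k$ lie in the closed unit ball bundle. They are homologous in the K\"ahler manifold $\PP(T_2\oplus\cO)$, so they have the same volume. By Bishop's theorem (\cite{Bis64}), a subsequence converges to a cycle with connected support $Z$. This set meets both the zero section and the unit sphere bundle.

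It is also tangent to $\mathcal{H}$. Indeed, tangency means that $\int_Z\gamma\wedge\kappa^{d-1}=0$, where $\kappa$ is a K\"ahler form and $\gamma$ is a semipositive $(1,1)$-form with kernel $\mathcal{H}$, and this condition passes to the limit. Using resolutions of the components of $Z$, we join a zero vector to a unit vector by a piecewise smooth path tangent to $\mathcal{H}$. Such a path solves a linear differential equation along its projection to $X$, so it vanishes identically. This is a contradiction.
\end{proof}

\subsection{Lifting vector fields}

\begin{lemma}\label{lift}
Let $g$ be a meromorphic map from $X$ to a compact reduced complex space, holomorphic on $X^\circ$. Suppose that $g(x)$ and $g(x')$ are uniformly close whenever $x$ and $x'$ are joined in $X^\circ$ by a sufficiently short path tangent to $T_2$. Then local sections of $T_2$ lift to holomorphic vector fields on the normalized graph $\Gamma_g$ of $g$.
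\end{lemma}
\begin{proof}
Let $p\colon\Gamma_g\to X$ be the projection, and let $\varphi_t$ be the complex flow of a local section of $T_2$. Consider the meromorphic map $G(t,u)=g(\varphi_t(p(u)))$. If $p(u)$ and $\varphi_t(p(u))$ lie in $X^\circ$, then the orbit meets $X\setminus X^\circ$ at a discrete set of times. So the two points are joined in $X^\circ$ by a path tangent to $T_2$ of length $O(|t|)$.

As $g\circ p$ is holomorphic, it follows that $G$ has bounded coordinates in a chart near each point $(0,u)$. By normality $G$ is holomorphic there. The map $(\varphi_t\circ p,G)$ takes values in the graph, and lifts to $\Gamma_g$. Its derivative at $t=0$ is the required vector field.
\end{proof}

This applies to $X\dashrightarrow\bar Y$. A path of length $\ell$ in $X^\circ$ tangent to $T_2$ projects to a path tangent to $\cV$, say from $y$ to $y'$. By Lemma \ref{harnack}, its lifts tangent to $T_2$ move the whole fibre with at most $C$ times the original speed. The fibres have constant volume, so Stokes' theorem gives
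\[
\Big|\int_{F_{y'}}\phi-\int_{F_y}\phi\Big|\le C'\ell\,\sup|d\phi|
\]
for every smooth $2d$-form $\phi$. The compact space $\bar Y$ has the topology of weak convergence of currents, so the hypothesis of Lemma \ref{lift} holds. Thus sections of $e^*T_2$ define vector fields on $\Gamma$.

\subsection{A smooth base}

Let $\rho\colon Z\to Y$ be a holomorphic map from a normal space, with $\rho^{-1}(Y^\circ)$ dense. We say that $\cV$ \emph{extends} to $Z$ if $\rho^*\cV$ extends to a vector bundle on $Z$ whose Hermitian norms are locally comparable to $\|\cdot\|$. By Riemann's extension theorem such an extension is unique, and therefore compatible with pullback. Lemma \ref{harnack} says that $\cV$ extends to $\Gamma$, as $e^*T_2$.

\begin{lemma}\label{base}
There is a projective modification $Y'\to Y$, with $Y'$ smooth and isomorphic to $Y$ over $Y^\circ$, such that $\cV$ extends to $Y'$ and the inclusion $\cV\subset T_{Y^\circ}$ extends to a holomorphic map $\iota\colon\cV\to T_{Y'}$.
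\end{lemma}
\begin{proof}
\emph{Step 1: local covers.} Let $y\in Y$. Cutting $\Gamma$ by $d$ general functions through a point of $q^{-1}(y)$, we find an irreducible germ in $\Gamma$ which is finite and surjective over the germ $(Y,y)$. The bundle $\cV$ extends to the normal Galois closure of this germ, and the extension is equivariant by uniqueness. After shrinking, it is the trivial bundle attached to a representation of the Galois group.

Divide by the kernel of this representation. We obtain a finite Galois cover $\tilde Y$ of a neighbourhood of $y$, with group $G$, such that $\cV$ extends to $\tilde Y$ as $\tilde Y\times\C^{n_2}$ and $G$ acts faithfully on $\C^{n_2}$.

Let $Z$ be $\Gamma$, or $Y^\circ$, or another cover of this kind. Let $\tilde Z$ be the normalization of the union of the components of $Z\times_Y\tilde Y$ which dominate an open set of $Z$. On $\tilde Z$ the extension of $\cV$ is pulled back both from $Z$ and from $\tilde Y$. So the stabilizer in $G$ of a point of $\tilde Z$ acts on the fibre both trivially and faithfully. Hence $G$ acts freely on $\tilde Z$, and $\tilde Z\to Z$ is \'etale.

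Take $Z=\Gamma$, and let $\tilde q\colon\tilde\Gamma\to\tilde Y$ be the projection. Sections of $\cV$ on $\tilde Y$ pull back to sections of $e^*T_2$, hence to vector fields on $\tilde\Gamma$. These descend to $\tilde Y$, because $\tilde q_*\cO=\cO$. They then lift to the functorial resolution $\tilde Y'$ of $\tilde Y$, as does the action of $G$.

\emph{Step 2: $G$ acts freely on $\tilde Y'$.} Suppose that an element $g$ of prime order $p$ has a fixed point. In local coordinates it is diagonal, with eigenvalues $\zeta^{m_i}$, where $\zeta$ is a primitive $p$-th root of unity and $1\le m_i\le p$. The discs $t\mapsto(c_it^{m_i})_i$ are equivariant for the rotation $t\mapsto\zeta t$, and they fill an open set. Choose one, $\Delta\to\tilde Y'$, whose general point lies over $Y^\circ$.

Let $\mathcal{X}$ be the reduced component of $\tilde\Gamma\times_{\tilde Y}\Delta$ which dominates $\Delta$. It is proper and flat over $\Delta$, with rationally connected general fibre. So its central fibre satisfies $\chi(\mathcal{X}_0,\cO)=1$. But $g$ acts freely on $\mathcal{X}_0$, since it acts freely on $\tilde\Gamma$. The Euler characteristic of a coherent sheaf is multiplicative in finite \'etale covers, by d\'evissage and Hirzebruch--Riemann--Roch. Thus $p$ divides $1$, a contradiction.

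\emph{Step 3: gluing.} Cover $Y$ by finitely many relatively compact charts of this kind, and resolve their disjoint union. By Step 1, any two charts are related by an \'etale correspondence. Functoriality shows that the manifolds $\tilde Y'/G$ glue to a modification $Y'\to Y$, which is an isomorphism over $Y^\circ$. The exceptional divisors of the successive blow-ups glue as well, and a suitable combination of them is relatively ample. As $G$ acts freely, $\cV$ and its map to the tangent bundle descend to $Y'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{reduction}]
The manifold $Y'$ of Lemma \ref{base} is K\"ahler. By Lemmas \ref{harnack} and \ref{base}, the differential of $X\dashrightarrow Y'$ is bounded on $T_2$, so Lemma \ref{lift} applies. Let $X'$ be the functorial resolution of the normalized graph, with projections $\pi\colon X'\to X$ and $f'\colon X'\to Y'$.

Lifting vector fields gives a map $\pi^*T_2\to T_{X'}$ which is a right inverse of $\pr_2\circ d\pi$. The kernel of $\pr_2\circ d\pi$ and the image of this right inverse make $X'$ a split manifold, and $\pi$ a split modification. By uniqueness of extensions, $\pi^*T_2=f'^*\cV$.

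The projection $\theta\colon T_{Y^\circ}\to\cV$ is a $\cV$-valued $1$-form whose pullback to $X'$ extends holomorphically, as $\pr_2\circ d\pi$. Wedge this extension with the $d$-th power of a K\"ahler form, and push forward by $f'$. The result is a $\bar\partial$-closed $\cV$-valued current of type $(1,0)$, which extends a non-zero constant multiple of $\theta$. So $\theta$ is holomorphic on $Y'$, and $\theta\circ\iota=\mathrm{id}$. The splitting $T_{Y'}=\ker\theta\oplus\iota(\cV)$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
We argue by induction on $n$. The theorem is trivial if a summand is zero, and Section \ref{sec:nonuni} covers the non-uniruled case. Otherwise take $f'\colon X'\to Y'$ as in Proposition \ref{reduction}. By induction there is a split modification $g\colon Y''\to Y'$ with $Y''$ almost orthogonal. Let $X''$ be the functorial resolution of the reduced main component of $X'\times_{Y'}Y''$, with its projection $f''\colon X''\to Y''$.

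A local section $\xi$ of $T_2$ on $Y''$ defines the vector field $\big((df'|_{T_2})^{-1}dg(\xi),\,\xi\big)$ on the fibre product. Its flow preserves the main component, so it lifts to $X''$. These lifts span a subbundle $T_2$ of $T_{X''}$ which $df''$ maps isomorphically onto $f''^*T_2$. It is complementary to $T_1:=\ker(\pr_2\circ df'')$.

This splitting agrees with that of $X'$ on a dense open set, so $X''\to X$ is a split modification. By Lemma \ref{adiabatic}, $X''$ is almost orthogonal.
\end{proof}

\section{Refined Hodge decomposition}\label{sec:final}

We return to a splitting with $r$ summands. Let $D_j$ be the derivation of $H^*(X,\C)$ which acts as $\alpha_j$ on $H^q(X,\Omega^\alpha)$, and define $\bar D_j$, $E_j$ and $J_j$ as before. The $D_j$ are semisimple and commute with one another.

\begin{proof}[Proof of Theorem \ref{thmA}]
For $I\subset\{1,\dots,r\}$, consider the splitting of $T_X$ into $\bigoplus_{j\in I}T_j$ and the sum of the other summands. Its operator $D$ is $D_I=\sum_{j\in I}D_j$. Pullback by a split modification is injective on cohomology, and commutes with $D$ and $\bar D$. So Theorem \ref{thmC} and Proposition \ref{commute} give $[D_I,\bar D_I]=0$. Taking $I=\{j\}$ and $I=\{j,k\}$, we obtain
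\[
[D_j,\bar D_j]=0,\qquad[D_j,\bar D_k]=-[D_k,\bar D_j].
\]
The operator $D_j$ commutes with $D_k$ and $\bar D_j$, hence with the last bracket. Thus $(\operatorname{ad}D_j)^2\bar D_k=0$. As $\operatorname{ad}D_j$ is semisimple, $[D_j,\bar D_k]=0$.

So the $2r$ operators $D_j,\bar D_k$ are simultaneously diagonalizable. Their joint eigenspaces are the spaces of Definition \ref{def:main}, which proves the decomposition. Conjugation exchanges $H^{\alpha,\beta}$ and $H^{\beta,\alpha}$ by definition.

The operators are derivations and commute with pullbacks, so the grading is multiplicative and is preserved by pullbacks. The top cohomology has type $(\underline{n},\underline{n})$, where $\underline{n}=(n_j)_j$. By Poincar\'e duality, pushforward along a morphism $X\to Y$ shifts both $\alpha$ and $\beta$ by $\underline{n}(Y)-\underline{n}(X)$.
\end{proof}

\noindent The class of a closed form of refined type $(\alpha,\beta)$ lies in $H^{\alpha,\beta}(X)$. So whenever the decomposition of \cite{For23} is defined, it coincides with ours.

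\begin{proof}[Proof of Theorem \ref{thmB}]
By Lemma \ref{splitpart}, the projection onto $\ker J_j$ preserves $\cP$. It removes the components of types $(1_j,1_k)$ and $(1_k,1_j)$ with $k\ne j$. Applying these projections for all $j$, we find that $a=\sum_j\omega_j$ lies in $\cP$.

Use the Hodge inner product of $a$, and apply Proposition \ref{sl2} to the splitting $T_j\oplus\bigoplus_{k\neq j}T_k$. The normal operator $E_j$ has the real eigenvalues $\alpha_j+\beta_j$, so it is self-adjoint. Therefore
\begin{equation}\label{weight}
E_j-n_j=[L_{\omega_j},\Lambda],
\end{equation}
and $(L_{\omega_j},E_j-n_j,L_{\omega_j}^*)$ is an $\mathfrak{sl}_2$-triple. Since $L_{\omega_j}$ is homogeneous of degree $(1_j,1_j)$, this gives the stated isomorphisms.

Finally $J_ja=0$, so $J_j$ is skew-adjoint by Lemma \ref{adjoints}. Hence $D_j$ and $\bar D_j$ are self-adjoint, and their joint eigenspaces are orthogonal.
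\end{proof}

\begin{remark}
Suppose that the classes $\omega_j$ are rational for some K\"ahler class $\omega$. By \eqref{weight}, the operators $E_j$ are then defined over $\Q$. So $\bigoplus_{\alpha+\beta=(1,\dots,1)}H^{\alpha,\beta}(X)$ is spanned by a sublattice of $H^r(X,\Z)/\mathrm{torsion}$, which is an effective plectic Hodge structure of weight $(1,\dots,1)$. The construction of \cite{For23} then attaches $r$ plectic Jacobians to $X$. We make no claim that these complex tori are algebraic.
\end{remark}

\end{document}
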